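\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[subsection]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}
\numberwithin{equation}{subsection}

\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bT{\mathbb T}
\def\Qb{\bar{\mathbb Q}}
\def\cO{\mathcal O}\def\cN{\mathcal N}\def\cM{\mathcal M}\def\cW{\mathcal W}
\def\th{\vartheta}\def\eps{\epsilon}\def\la{\lambda}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\ind}{ind}

\title[Absolute sets and Ax--Lindemann]{Absolute sets and an Ax--Lindemann theorem in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

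\begin{document}

\begin{abstract}
We determine the algebraic relations satisfied by the monodromy of an algebraic family of flat connections defined over a number field. The rank and the smooth projective variety are arbitrary. The family is required to degenerate, generically at infinity, to regular fibers of the Hitchin map. We show that its Zariski closure in the Betti moduli space is also algebraic in the de Rham moduli space, and is an absolute set in the sense of Budur and Wang. The dimension of this closure is twice that of an abelian variety which can be read off from the WKB expansion of the family.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth connected projective variety over $\Qb\subset\bC$. The Riemann--Hilbert correspondence
$$RH:\cM_{DR}(X,r)\longrightarrow\cM_B(X,r)$$
sends a flat connection of rank $r$ to its monodromy. It is an isomorphism of analytic spaces which is not algebraic in general. The question is: {\it when does the monodromy of an algebraic family of connections satisfy a polynomial identity?}

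One source of identities was identified by Simpson \cite{Si93} and Budur--Wang \cite{BW}. A Zariski closed subset of $\cM_B(X,r)$ is {\it absolute $\bC$-closed} if it stays Zariski closed when it is transported to the de Rham side, conjugated by any $\sigma\in Gal(\bC/\bQ)$, and transported back to $\cM_B(X^\sigma,r)$. By \cite{BW}, the loci defined by the usual functors on constructible sheaves are absolute. In rank one, absolute sets are built from translated subtori. The proof rests on a criterion of Ax--Lindemann type \cite[\S 9.2]{BW}, for a de Rham subvariety contained in a Betti subvariety of the same dimension.

In rank one, $RH$ is an isomorphism of commutative Lie groups. This case was treated by Simpson \cite{Si93}, revisited by Oswal \cite{Os}, and recently extended to an Ax--Schanuel theorem by Pila--Tsimerman \cite{PT}. In higher rank there is no group law. The results of \cite{BLW} and \cite{BBT} in that setting apply rank one transcendence to the eigenvalues of local monodromy.

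We show that, under a condition at infinity, absolute sets are the only source of identities, in every rank.

\subsection{The Ax--Lindemann theorem}
Let $M$ be an irreducible component of the moduli space, with reduced structure, containing a simple local system. Simpson compactified $M_{DR}$ by adding Higgs bundles up to scaling. We call a subvariety $Y\subset M_{DR}$ {\it regular at infinity} if each irreducible component of its boundary meets a regular fiber of the Hitchin map (Definition \ref{defReg}). The general fiber is regular. If $X$ is a curve of genus at least two, the fiber over any smooth spectral curve is regular, apart from the zero fiber in rank one.

\begin{thrm}\label{main}
Let $Y\subset M_{DR}$ be an irreducible closed subvariety which is defined over $\Qb$ and regular at infinity. Let $W$ be the Zariski closure of $RH(Y)$ in $M_B$. Then:
\begin{enumerate}
\item $RH^{-1}(W)$ is an algebraic subvariety of $M_{DR}$ defined over $\Qb$.
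\item $W$ is absolute $\bC$-closed. Its conjugate by $\sigma$ is the Zariski closure of $RH(Y^\sigma)$.
\item If $\dim Y>0$, then $\dim W=2\dim A$ for an abelian subvariety $A$ of a regular Hitchin fiber meeting the boundary of $Y$.
\end{enumerate}
\end{thrm}

Thus the Betti closure of $Y$ is the smallest absolute closed set containing it.

The abelian variety is explicit. Near a regular fiber $F$ there are formal functions $a_\gamma$, indexed by the lattice $H^1(F,2\pi i\bZ)$. On a curve they are the Voros periods of the WKB method. The lattice vectors vanishing on $A$ are those for which $a_\gamma$ is constant on $Y$. So (3) has the shape of the Lindemann--Weierstrass theorem: {\it the transcendence degree of the monodromy is the dimension over $\bQ$ of the span of the $a_\gamma|_Y$ modulo constants.} No genericity is assumed of the periods of $F$. Indeed, if $\dim Y>0$ and $W\ne M$, then $F$ is not simple.

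\subsection{Other results}
The following consequences are immediate.

\begin{cor}
Let $Y$ be as in Theorem \ref{main}.
\begin{enumerate}
\item $RH(Y)$ is Zariski dense in $M_B$ unless it lies in a proper absolute $\bC$-closed subset of $M_B$.
\item The field generated by the traces of monodromy on $Y$ has even transcendence degree over $\bC$. This degree is the same for all Galois conjugates of $(X,Y)$.
\end{enumerate}
\end{cor}

\begin{cor}
Let $X$ be a curve of genus at least two. Let $\nabla$ be a connection and $\theta\neq0$ a Higgs field on the same vector bundle, all defined over $\Qb$. If the spectral curve of $\theta$ is smooth, then the Zariski closure of the monodromies of the pencil $\nabla+t\theta$ is an absolute set of even dimension.
\end{cor}

\begin{rmk}
The theorem is false over $\bC$. Take a curve of genus at least two with simple Jacobian, and a holomorphic form $\omega\ne0$ with zero period on some nonzero integral class. The Betti closure of the line $d+t\omega$ is a proper nontrivial subtorus, and it is not de Rham algebraic by \cite{Si93}.

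We expect that regularity at infinity can be dropped, but we do not prove this. We also make no claim that $W$ is defined over $\Qb$ on the Betti side.
\end{rmk}

\subsection{Method}
Section 2 constructs torus coordinates near a regular fiber. Section 3 uses W\"ustholz's theorem to show that their expansions along an algebraic arc satisfy only multiplicative relations. Section 4 turns these formal relations into exact ones and identifies $W$ near infinity. Section 5 proves that $W$ is de Rham algebraic when $Y$ is a curve, and Section 6 reduces to this case.

Several ideas are borrowed. The formal coordinates are an intrinsic form of WKB abelianization, cf.\ \cite{Ar}. Sectorial torus charts, and the sorting of their discrepancies along rays, come from Gaiotto--Moore--Neitzke \cite{GMN} and Kontsevich--Soibelman \cite{KS}; we do not need Borel summability. Proving algebraicity by counting sections goes back to Siegel, Andreotti and Hartshorne, see \cite{Bo}.

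\section{Moduli of connections near infinity}

In this section we show that $M$ looks like an algebraic torus in every sector near a regular Hitchin fiber.

\subsection{Notation}
Restricting to a smooth ample complete intersection curve over $\Qb$, we regard $M$ as a subvariety of the moduli space of that curve. We identify $M_B$ and $M_{DR}$ as analytic spaces. We use the following facts from \cite{Hi,HKLR,Si97}.

The space $M_{Hod}$ of $\la$-connections is quasi-projective and defined over $\Qb$. The fibers of $\la:M_{Hod}\to\mathbb A^1$ over $1$ and $0$ are $M_{DR}$ and $M_{Dol}$. Scaling gives a $\bC^*$-action, with generator $E$ satisfying $E\la=\la$. Division by $\la$ gives an invariant map $\rho:M_{Hod}\setminus M_{Dol}\to M$. The Hitchin map $h:M_{Dol}\to B:=h(M_{Dol})$ is proper and equivariant.

The locus $M^\circ$ of smooth simple points is hyperk\"ahler. Let $\omega_I$ and $\Omega_I$ be the K\"ahler form and the holomorphic symplectic form of $M^\circ_{Dol}$. The form $\Omega_I$ has weight one, and the circle action is Hamiltonian for $\omega_I$. Along $M^\circ_{Dol}$, the family $M_{Hod}$ is the twistor family. Its Kodaira--Spencer class is a nonzero multiple of $\Omega_I^{-1}\omega_I$, and $\rho$ maps the circle $|\la|=1$ of a twistor line to a circle orbit. The Goldman form $\Omega$ is an algebraic symplectic form on $M^\circ_{DR}$, cohomologous to a multiple of $\omega_I$.

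The quotient $\bar M=(M_{Hod}\setminus h^{-1}(0))/\bC^*$ is a compactification of $M_{DR}$ \cite[\S 11]{Si97}. It is projective. Indeed, a power of a linearized very ample bundle on $M_{Hod}$ descends to $\bar M$. Twist it by a large divisible multiple of the boundary. The result has sections embedding $M_{DR}$. It is also ample on the boundary, whose normal bundle comes from $\cO(1)$ on $(B\setminus0)/\bC^*$. By the Zariski--Fujita theorem it is semi-ample. Being positive on all curves, it is ample.

\subsection{Regular fibers}

\begin{defn}\label{defReg}
A point $b\in B\setminus0$ is {\bf regular} if $B$ is smooth at $b$, the fiber $h^{-1}(b)$ lies in $M^\circ$, and $h$ is submersive along it. A {\bf regular fiber} is a connected component of such a fiber. A subvariety $Y\subset M_{DR}$ is {\bf regular at infinity} if every irreducible component of $\bar Y\setminus Y\subset\bar M$ meets the image of a regular fiber.
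\end{defn}

\begin{prop}
The general point of $B$ is regular if $\dim M>0$. Regular fibers are Lagrangian, and are torsors under abelian varieties.
\end{prop}

\begin{proof}
Let $Z$ be $M_{Dol}$, or a component of one of its iterated singular and non-simple loci. Decomposing the general point into simple summands, we lift $Z$ along a finite direct sum map to a product of moduli spaces. There it is generically a hyperk\"ahler submanifold of the stable locus.

Let $u,v$ be homogeneous functions on $B$ of degrees $k,l$. Along a ray $s\cdot(\mathcal E,\theta)$, $s\to\infty$, the Higgs field has sup norm $O(s)$ for the harmonic metric \cite[Proposition 2.1]{Mo}. Hence $|d(u\circ h)|=O(s^{k-1})$, and similarly for $v$. Their Poisson bracket on $Z$ is then $O(s^{k+l-2})$. It is homogeneous of degree $k+l-1$, so it vanishes. Therefore $\dim h(Z)\le\frac12\dim Z$.

The nilpotent cone is isotropic \cite{Gi}, so it meets each stratum in at most half its dimension. Hence $\dim B=\frac12\dim M$, while $h(M\setminus M^\circ)$ has smaller dimension. The claims follow from generic smoothness and the Liouville--Arnold theorem.
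\end{proof}

\subsection{Formal coordinates}
Fix a regular fiber $F$ over $b$ and a small polydisc $\Delta\subset B$ about $b$. Let $\hat\cO$ be the $\la$-adic completion of the analytic structure sheaf of $M_{Hod}$, on the component of $h^{-1}(\Delta)$ containing $F$. Put
$$\Gamma=H^1(F,2\pi i\bZ),\qquad \bT=\Hom(\Gamma,\bC^*).$$
Let $F^\natural$ be the space of normal vectors to $F$ in $M_{Hod}$ on which $d\la=1$. It is a torsor over $F$ under $T_b\Delta$.

\begin{prop}\label{formal}
There are multivalued sections $a_\gamma$ of $\la^{-1}\hat\cO$, linear in $\gamma\in H^1(F,\bC)$, with additive monodromy $\gamma$ and with $Ea_\gamma=0$. They are unique up to constants. Moreover:
\begin{enumerate}
\item The restriction of $\la a_\gamma$ to $\la=0$ is a function $Z_\gamma$ on $\Delta$, homogeneous of degree one. The map $\gamma\mapsto dZ_\gamma$ is an $\bR$-linear isomorphism $\Gamma_\bR\to T^*_b\Delta$.
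\item Let $\xi_\gamma$ be the derivative of $\la a_\gamma$ along a vector of $F^\natural$. Then $e^\xi:F^\natural\to\bT$ is biholomorphic.
\item If $F$ is defined over $\Qb$ and $\gamma\in H^1_{dR}(F/\Qb)$, then the completion of $da_\gamma$ along $F$ is defined over $\Qb$. Its construction commutes with Galois conjugation.
\end{enumerate}
\end{prop}

\begin{proof}
The first order deformation of $M_{Dol}$ gives a Bockstein operator $\beta$ on $R^\bullet h_*\cO=\bigwedge^\bullet R^1h_*\cO$. It is a derivation with $\beta^2=0$. Up to a constant, it sends a function on $\Delta$ to the contraction of $\omega_I$ with its Hamiltonian vector field. Since $\omega_I$ is K\"ahler on the fibers, $\beta$ induces an isomorphism $\Omega^1_\Delta\cong R^1h_*\cO$. So $(R^\bullet h_*\cO,\beta)$ is the de Rham complex of $\Delta$.

This has two consequences. First, the leading coefficient of a global section of $\hat\cO$ is killed by $\beta$, hence constant. So $H^0(\hat\cO)=\bC[[\la]]$. Second, let $f$ be a \v Cech $1$-cocycle of $\hat\cO$. Its class modulo $\la$ is killed by $\beta$, so equals $\beta g$ for some $g$. Lifting $g$ to a cochain gives $f=\partial(\tilde g/\la)+\la f'$ with $f'$ a cocycle. By iteration, $f$ is the coboundary of a cochain of $\la^{-1}\hat\cO$.

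Applied to constant cocycles, this gives $a_\gamma$, uniquely up to $\la^{-1}\bC[[\la]]$. The function $Ea_\gamma$ is single-valued, so it is a series in $\la$. We normalize $a_\gamma$ so that it is a constant $\kappa_\gamma$.

By construction $dZ_\gamma$ corresponds, up to sign, to the image of $\gamma$ in $H^1(F,\cO)$. This gives (1). The map $e^\xi$ is equivariant under $T_b\Delta$. The induced map of compact complex tori $F\to\bT/T_b\Delta$ is an isomorphism on $H^1(\,\cdot\,,\bZ)$, hence an isomorphism. This gives (2), and the same holds for nearby fibers.

We check that $\kappa=0$. Take a basis $\gamma_i$ of $\Gamma$. By (2), the forms $\alpha_i=da_{\gamma_i}-\kappa_{\gamma_i}d\la/\la$ are a basis, over $\hat\cO[1/\la]$, of the forms killed by contraction with $E$. Write $\rho^*\Omega=\sum q_{ij}\alpha_i\wedge\alpha_j$. The $q_{ij}$ are global and $E$-invariant, so they form a constant invertible skew matrix. Integrate over the product of a loop in $F$ and a small circle in $\la$. The right side gives a nonzero multiple of the value of $\sum q_{ij}\kappa_{\gamma_i}\gamma_j$ on the loop. On the left, move the circle to $|\la|=1$ along twistor lines. We get a multiple of the integral of $\omega_I$ over a torus swept out by a Hamiltonian circle action, which is zero. Hence $\kappa=0$.

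For (3), the Bockstein argument applies equally to the completion of $M_{Hod}$ along $F$, analytic or algebraic. The de Rham cohomology of this formal scheme is that of $F$. Represent $\gamma$ over $\Qb$ by closed forms $\eta_i$ and a cocycle $f_{ij}$ with $\eta_i-\eta_j=df_{ij}$. Write $f_{ij}=(g_i-g_j)/\la$. The forms $\eta_i-d(g_i/\la)$ glue, and can be normalized over $\Qb$ as before. By uniqueness the result is $da_\gamma$.
\end{proof}

\subsection{Holomorphic coordinates}
Put $t=1/\la$. For an angle $\th$ define $x_\th\in\Hom(\Gamma,\bR)$ by
$$x_\th(\gamma)=\re\big(e^{i\th}Z_\gamma(b)\big).$$
This vector is nonzero, by Proposition \ref{formal}(1) and because $b\neq0$. Fix a Euclidean norm on $\Gamma_\bR$ for which $\Gamma$ has an orthonormal basis. Write $\chi^\gamma$ for the characters of $\bT$, and $x=\log|\chi|\in\Hom(\Gamma,\bR)$.

A {\bf tube at $\th$} is the subset of $\bT$ where $|x|$ is large and $x$ lies in an open convex cone about $x_\th$. We shrink tubes freely. A function is {\bf flat} if it is $O(|t|^{-N})$ for all $N$.

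Suppose the cone contains the closed $\eps$-ball about $x_\th$. If $f=\sum f_\gamma\chi^\gamma$ is holomorphic on the tube and $f=O(e^{k|x|})$, then Cauchy's inequalities give
\begin{equation}\label{support}
f_\gamma\ne0\ \Longrightarrow\ x_\th(\gamma)+\eps|\gamma|\le Ck,
\end{equation}
with $C$ independent of $f$ and $k$. If $f$ tends to zero, then $k=0$ is allowed and $f_0=0$. Hence $f$ decays exponentially on a smaller tube.

Let $\cN$ be the space of local leaves of $E$ in a neighborhood of $F$. Concretely, extend $h$ smoothly to a map $\tilde h$ on that neighborhood, and take the preimage of a hypersurface $\Delta'\ni b$ transverse to $E$. Then $\cN$ is a complex manifold with a smooth divisor $\{\la=0\}$. Off the divisor, $\rho:\cN\to M$ is a local biholomorphism. We regard functions on $\cN$ as $E$-invariant functions near $F$.

\begin{prop}\label{charts}
For every $\th$ there is a biholomorphism $\chi$ from an open subset of $\cN\setminus\{\la=0\}$ onto a tube at $\th$, with the following properties.
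\begin{enumerate}
\item Its domain contains all points close to $F$ with $\arg t$ close to $\th$. On it, $\log\chi^\gamma$ has the asymptotic expansion $a_\gamma$.
\item On the overlap of two such charts, $\log(\chi_+^\gamma/\chi_-^\gamma)$ tends to zero.
\item Fix an affine embedding of $M_B$. Polynomials of degree $\le k$ pull back to holomorphic functions which are $O(e^{Ck|x|})$, with $C$ independent of $k$.
\end{enumerate}
\end{prop}

\begin{proof}
By Borel's lemma and a partition of unity, choose smooth functions $\tilde a_\gamma$ with monodromy $\gamma$ such that $\la\tilde a_\gamma$ has Taylor series $\la a_\gamma$. Restrict them to $\cN$. Then $\bar\partial\tilde a_\gamma$ is flat, together with all its derivatives.

We have $\re\tilde a=\re(tZ(\tilde h))+O(1)$. By Proposition \ref{formal}(1), the map $(t,b')\mapsto\re(tZ(b'))$ sends the product of a small sector and a neighborhood of $b$ in $\Delta'$ diffeomorphically onto a cone about $x_\th$. So $e^{\tilde a}$ is proper over a tube. It has degree one, since on each fiber of $(t,\tilde h)$ it induces an isomorphism on $H_1$. Take local coordinates $(\la,w,h)$, with $w$ along the fibers. In the variables $(w,h/\la)$, the differential of $\tilde a$ tends to that of $\xi$, which is invertible. Hence $e^{\tilde a}$ is a diffeomorphism onto a tube, and the derivatives of its inverse grow polynomially. The complex structure of $\cN$ thus becomes a flat perturbation of the standard one.

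Take the tube in the form
$$\psi(x):=(R^2+|x|^2)^{1/2}-(1+\eta)\langle x,x_\th\rangle/|x_\th|<0,$$
with $\eta$ small and $R$ large. Let $l_i$ be a basis of linear forms in $x$, each positive and comparable to $|x|$ on the tube. The functions $\psi$, $|x|^2$ and $\varphi=-\sum\log l_i$ have Hessians bounded below by a power of $|x|$. So they are strictly plurisubharmonic for the perturbed structure. In particular the tube is Stein, with exhaustion $|x|^2-\log(-\psi)$.

The top power of $\rho^*\Omega$ trivializes the canonical bundle. It is meromorphic on $\cN$, so its norm lies between two powers of $|x|$. Apply H\"ormander's theorem with weight $N\varphi$ \cite[VIII.6]{De}, followed by interior estimates. We get solutions of $\bar\partial u_N=\bar\partial\tilde a_\gamma$ which decay on a smaller tube faster than a prescribed power of $|x|$, once $N$ is large. Two of them differ by a holomorphic function tending to zero, hence decaying exponentially. To justify the last step, use the holomorphic coordinates $\chi^\gamma=\exp(\tilde a_\gamma-u_N)$ for one large $N$, with $\gamma$ in a basis of $\Gamma$. These are coordinates because they are $C^1$-close to $e^{\tilde a}$. Thus $u_N$ is flat.

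This proves (1). Since $\tilde a$ does not depend on $\th$, (2) follows. The $\la$-connections involved lie in a compact family. So their monodromy matrices are $O(e^{C|t|})$ by Gronwall's inequality, which gives (3).
\end{proof}

\section{Periods and formal exponentials}

This section is where the field $\Qb$ enters.

\subsection{W\"ustholz's theorem}
We use the following case of the analytic subgroup theorem \cite{Wu}; see also \cite{HW}.

\begin{thrm}[W\"ustholz]\label{wus}
Let $G$ be an abelian variety over $\Qb$, let $s\in H^1_{dR}(G/\Qb)$, and let $\gamma\in H_1(G,\bZ)$. If $\int_\gamma s$ is algebraic, then there is an abelian subvariety $G'\subset G$ with $\gamma\in H_1(G',\bZ)$ and $s|_{G'}=0$. In particular the period is zero.
\end{thrm}

\subsection{Independence of exponentials}
The series in the next lemma need not converge.

\begin{lemma}\label{indep}
Let $V\subset\bC$ be a finite-dimensional $\Qb$-vector space. Let $f_1,\dots,f_n\in\tau V[[\tau]]$, and suppose that $f_i-f_j$ has a transcendental coefficient whenever $i\ne j$. Then the series $e^{f_i}$ are linearly independent over $\bC$.
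\end{lemma}

\begin{proof}
Otherwise there is a relation over $K=\Qb(V)$. Take one, $\sum c_ie^{f_i}=0$, with the fewest terms, and discard the other indices. Dividing by $e^{f_1}$, assume $f_1=0$. Embed $K$ over $\Qb$ in a field $\bC((\eps))$ so that some coefficient of $f_2$ has a pole.

The valuation is bounded below on $V$. Writing $f_i=\sum f_{ik}\tau^k$, the number $\kappa=\max_{i,k}(-\mathrm{val}(f_{ik})/k)$ therefore exists and is positive. After extracting a root of $\eps$ it is an integer. Then $f_i(\eps^\kappa z)\in\bC[z][[\eps]]$. Let $P_i(z)$ be its value at $\eps=0$. We have $P_i(0)=0$ and $P_1=0$, and some $P_i$ is nonzero. The relation becomes
$$\sum c_i(\eps)\,e^{P_i(z)}\,U_i=0,\qquad U_i\in1+\eps\,\bC[z][[\eps]].$$
Distinct exponentials $e^{P}$ with $P(0)=0$ are linearly independent over $\bC[z]$. Apply this to the coefficient of each power of $\eps$. The terms with $P_i=0$ then form a shorter relation, a contradiction.
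\end{proof}

\subsection{The abelian variety of an arc}\label{arc}
An {\bf arc} is a holomorphic germ $y:(\bC,0)\to M_{Hod}$ with $y(0)$ in a regular fiber $F$ and $\la(y(\tau))=\tau^\ell$ for some $\ell\ge1$. Suppose that its Taylor series is defined over $\Qb$. Normalize the constants in the $a_\gamma$ so that
$$a_\gamma(y(\tau))=\sum_{k\ge-\ell,\ k\neq0}\langle\gamma,s_k\rangle\,\tau^k .$$
By Proposition \ref{formal}(3), each $s_k$ lies in the dual of $H^1_{dR}(F/\Qb)$. This dual is $H^1_{dR}(F^\vee/\Qb)$, where $F^\vee=\mathrm{Pic}^0(F)$, and $\Gamma=H_1(F^\vee,\bZ)$. So the numbers $\langle\gamma,s_k\rangle$ with $\gamma\in\Gamma$ are periods of $F^\vee$. They span a finite-dimensional $\Qb$-vector space. By Theorem \ref{wus} each is zero or transcendental, and
$$\Gamma_0=\{\gamma\in\Gamma\mid a_\gamma(y(\tau))=0\}$$
is the lattice of an abelian subvariety of $F^\vee$. Equivalently, taking $y(0)$ as origin, $\Gamma_0$ consists of the classes vanishing on an abelian subvariety $A\subset F$. It is the smallest abelian subvariety whose de Rham homology contains all the $s_k$. Put $m=\dim A$.

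\section{The Betti closure of an arc}

In this section $y$ is an arc defined over $\Qb$, and $W$ is the Zariski closure of $\rho(y)$ in $M_B$.

\subsection{Statement of results}
Split $\Gamma=\Gamma'\oplus\Gamma_0$, and choose the norm so that the splitting is orthogonal. In a chart of Proposition \ref{charts}, let $\chi$ now denote only the coordinates indexed by $\Gamma'$. Let $v$ be the vector of logarithms of the characters in a basis of $\Gamma_0$. Thus $v$ is flat along $y$. Directions in the $\tau$-disc are labeled by $\th=\arg t\in\bR/2\pi\ell\bZ$, where $t=\tau^{-\ell}$.

\begin{thrm}\label{local}
We have $\dim W=2m$. Moreover:
\begin{enumerate}
\item On a tube at each $\th$ there is a holomorphic, exponentially small function $u(\chi)$ whose graph $v=u(\chi)$ contains $y$ and is mapped by $\rho$ into $W$. These graphs agree on overlaps.
\item Let $y'$ be any arc with the same $\ell$ and the same initial point, such that $a_\gamma(y')=0$ for all $\gamma\in\Gamma_0$. Then $\rho(y')\subset W$.
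\end{enumerate}
\end{thrm}

\subsection{Indicators}
For a holomorphic function $f$ of exponential type in a sector, possibly vector-valued, let
$$\ind_f(\th)=\limsup_{|t|\to\infty,\ \arg t=\th}|t|^{-1}\log|f|.$$
By Phragm\'en--Lindel\"of, $\ind_f$ is either identically $-\infty$, or continuous and trigonometrically convex \cite[Lecture 8]{Le}. In the second case
\begin{equation}\label{trig}
2\cos\eta\cdot\ind_f(\th)\le\ind_f(\th-\eta)+\ind_f(\th+\eta),\qquad0\le\eta\le\pi/2,
\end{equation}
as long as these directions are in the sector. A nonzero function on a full punctured disc is in the second case.

For $\mu\in\Gamma'_\bQ$ put $\ord_\th\mu=-x_\th(\mu)$. The order of a series is the least order of its exponents.

\begin{lemma}\label{indicator}
Let $G(\chi)$ be a nonzero holomorphic function of exponential type on a tube at $\th$, or on a finite cover of such a tube. Along $y$, its indicator at $\th$ is $-\ord_\th G$.
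\end{lemma}

\begin{proof}
By (\ref{support}), $G$ has finitely many exponents below any given order. So by continuity it is enough to treat $\th$ outside a countable set. Write $a_\mu(y)=Q_\mu+f_\mu$, with $Q_\mu$ the polar part. For such $\th$, whenever $Q_\mu\ne Q_{\mu'}$, the real part of their difference tends to $\pm\infty$ like a power of $|t|$. Hence the terms of $G$ with one polar part $Q$ dominate all the others by a flat factor. Their sum is $e^Q$ times a function with asymptotic expansion $\sum G_\mu e^{f_\mu}$. The $f_\mu$ which occur are distinct, because $\Gamma'_\bQ\cap(\Gamma_0)_\bQ=0$. By \ref{arc} and Lemma \ref{indep}, the expansion is nonzero.
\end{proof}

\subsection{Removing the jumps}
Divide the circle of directions into finitely many closed intervals, each covered by one chart. For small $\eps>0$ consider the semigroups
$$K_\th=\{\mu\in\Gamma'\setminus0\mid\ord_\th\mu\ge\eps|\mu|\}.$$
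By (\ref{support}), the change of charts at a division point $\th$ has the form
$$\chi_+=\chi_-\,e^{g(\chi_-,v_-)},\qquad v_+=v_-+g'(\chi_-,v_-),$$
where $g$ and $g'$ are convergent series in $\chi_-$ with exponents in $K_\th$.

An {\bf approximation} consists of a refinement of the division and, for each interval $I$, a Laurent polynomial $u_I(\chi)$ whose exponents lie in $K_\th$ for all $\th\in I$. Its {\bf jump} at a division point $\th$ is
$$j_\th(\chi_-)=\big(v_+-u_+(\chi_+)\big)\big|_{v_-=u_-(\chi_-)}.$$
This is a convergent series with exponents in $K_\th$. Let $\delta_I(\tau)$ be the value of $v-u_I(\chi)$ along $y$. It is holomorphic and flat on a sector slightly larger than $I$.

\begin{lemma}\label{decay}
If all jumps have order at least $a>0$, then $\ind_{\delta_I}\le-a$ on $I$.
\end{lemma}

\begin{proof}
Near a division point we have $\delta_+=(1+S)\delta_-+J$. Here $S$ is a flat holomorphic matrix and $J$ is the jump evaluated along $y$. Sibuya's theorem says that a flat matrix cocycle on the circle of directions is the coboundary of sectorial holomorphic matrices tending to the identity \cite[\S 6.4]{Sib}. So write $1+S=G_+G_-^{-1}$. The flat functions $\delta'=G^{-1}\delta$ satisfy $\delta'_+-\delta'_-=J':=G_+^{-1}J$.

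Fix $0<a'<a$. Near the dividing rays, $J'=O(e^{-a'|t|})$. Cauchy's formula expresses $\tau^{-k}\delta'(\tau)$ through the integrals of $\zeta^{-k}J'(\zeta)/(\zeta-\tau)$ along these rays, and an integral over a fixed circle. Tilt the rays slightly away from $\tau$. We obtain
$$|\delta'(\tau)|\le C\,|\tau|^k\,(k/\ell)!\,(a')^{-k/\ell},$$
with $C$ independent of $k$. Now take $k/\ell$ close to $a'|t|$.
\end{proof}

Call a term $c\chi^\mu$ of $j_\th$ {\bf aligned} if $e^{i\th}Z_\mu(b)$ is real and negative. This means that $\th$ is a direction of fastest decay for $\chi^\mu$.

\begin{lemma}\label{aligned}
If some jump is nonzero, then some term of least order among all the jumps is not aligned.
\end{lemma}

\begin{proof}
Let $a$ be the least order, attained in $j_\th$, and suppose all terms of that order are aligned. By Lemma \ref{indicator}, $\ind_J(\th-\eta)=-a\cos\eta$ for small $\eta>0$. This exceeds $-a$. So Lemma \ref{decay}, applied to $\delta_-$, gives $\ind_{\delta_+}(\th-\eta)=-a\cos\eta$. By continuity $\ind_{\delta_+}(\th)=-a$. On the other hand, $\ind_{\delta_+}(\th+\eta)\le-a$ by Lemma \ref{decay}. Then (\ref{trig}) reads $-2a\cos\eta\le-a\cos\eta-a$, which is false.
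\end{proof}

\begin{prop}\label{series}
For every $\th$ there is a formal series $u_\th(\chi)$ with exponents in $K_\th$ such that
\begin{equation}\label{order}
\ind_{G(y)}(\th)=-\ord_\th G(\chi,u_\th(\chi))
\end{equation}
for every holomorphic $G(\chi,v)$ of exponential type, defined for $v$ near $0$ and $\chi$ in a finite cover of a tube at $\th$.
\end{prop}

\begin{proof}
Start with all $u_I=0$. Let $c\chi^\mu$ be a term of some $j_\th$ which is not aligned. Let $\th_\mu$ be the nearest direction at which $\mu$ is aligned. The order of $\mu$ increases from $\th$ to $\th_\mu$, so $\mu\in K_{\th'}$ for all $\th'$ between them. Make $\th_\mu$ a division point, and add $\pm c\chi^\mu$ to $u_I$ on the intervals between $\th$ and $\th_\mu$. With the right sign, this moves the term from $j_\th$ to $j_{\th_\mu}$, where it is aligned. Every other change, at a division point $\th'$ on the way, has exponents in $\mu+K_{\th'}$. So it has order at least $\ord_\th\mu+\eps$.

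There are finitely many terms below any order. Working upward in steps of $\eps$, finitely many moves make all terms of order less than $N$ aligned. By Lemma \ref{aligned}, there are then no terms of order less than $N$.

Fix $\th$, and let $u^{(N)}$ be the polynomial at this stage on the interval containing $[\th,\th+\eta]$ for small $\eta$. Later moves change it only by terms of order at least $N$ at $\th$. So $u^{(N)}$ converges formally to a series $u_\th$. By Lemma \ref{decay}, the indicator of $G(\chi,v)-G(\chi,u^{(N)})$ along $y$ is at most $C_G-N$ at $\th$. Apply Lemma \ref{indicator} to $G(\chi,u^{(N)})$, and let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $f$ be a polynomial of degree $\le k$ on $M_B$ which does not vanish on $W$. Along $y$ it is a nonzero function on the punctured disc, with indicator at most $Ck$. By (\ref{trig}) with $\eta=\pi/2$, its indicator is also at least $-Ck$. By (\ref{order}), $f(\chi,u_\th)$ therefore has an exponent $\mu$ with $x_\th(\mu)\ge-Ck$. All its exponents satisfy (\ref{support}), since that inequality is preserved by adding elements of $K_\th$. Hence $|\mu|\le C'k$.

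So the restrictions to $W$ of polynomials of degree $\le k$ are determined by $O(k^{2m})$ coefficients. This gives $\dim W\le2m$.

Next we show that $u_\th$ converges. Choose a basis $\mu_1,\dots,\mu_{2m}$ of $\Gamma'_\bQ$ such that $\{x\mid x(\mu_i)<0\}$ is a very narrow cone about $x_\th$, and such that $\Gamma'\subset\bigoplus\bZ\mu_i$. Put $z_i=\chi^{\mu_i}$. Then $u_\th$ is a power series in $z$ without constant term. Regular functions on $M_B$ are meromorphic in $(z,v)$ at the origin, with poles only on $z_1\cdots z_{2m}=0$.

Let $V$ be the germ at the origin of the closure of the preimage of $W$. It is analytic of dimension at most $2m$. By (\ref{order}), the ideal of $W$ vanishes on the formal graph of $u_\th$. Hence so does the ideal of some irreducible component $V_1$ of $V$. The completed local ring of $V_1$ is a domain of dimension at most $2m$, and it surjects onto $\bC[[z]]$. So this map is an isomorphism. Thus $u_\th$ converges, $V_1$ is its graph, and $\dim W=2m$.

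Choose $G$ vanishing on the other components of $V$ but not on $V_1$. By (\ref{order}) it does not vanish identically on $y$. So $y$ lies in $V_1$. The jump between two such graphs vanishes along $y$, hence is zero by Lemma \ref{indicator}. This proves (1).

For (2), cover the circle by finitely many of these graphs and evaluate $\delta=v-u(\chi)$ along $y'$. It is flat and the jumps vanish. As in Lemma \ref{decay}, the functions $G^{-1}\delta$ glue to a flat holomorphic function on the punctured disc. So they are zero. \qed

\section{Algebraicity}

So far the arc could have been transcendental. We now use that it is a branch of a complete curve.

\subsection{Statement of results}

\begin{thrm}\label{curve}
Theorem \ref{main} holds when $Y$ is a curve.
\end{thrm}

Let $T$ be a smooth projective curve over $\Qb$ with a finite map onto $\bar Y$. The points over the boundary are called punctures. If $T$ is sufficiently ramified there, then near each puncture the family $\nabla(\tau)$ of connections gives an arc $y(\tau)=\tau^\ell\nabla(\tau)$ defined over $\Qb$. By analytic continuation, each of these arcs has Betti closure $W$. Theorem \ref{local} gives $\dim W=2m$, which is part (3) of Theorem \ref{main}.

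\subsection{Extension across a puncture}
Fix a puncture, with its arc $y$ and its $A\subset F$. Local holomorphic extensions of $h$ to $M_{Hod}$ agree modulo $\la$. Let $b(\tau)=h(y(\tau))$ for one of them. In local coordinates $(\la,w,h)$ along $F$, substitute
$$\la=\tau^\ell,\qquad h=b(\tau)+\la p.$$
The charts $(\tau,w,p)$ glue to a manifold $\cM$ over the $\tau$-disc, which maps to $\bar M\times T$. Over $\tau\ne0$ it is open in $M\times T$. Its central fiber is $F^\natural$. The arc lifts to a section, through a point $o\in F^\natural$.

Translate $\xi$ so that $\xi(o)=0$, and write $\xi=(\xi',\xi'')$ according to $\Gamma=\Gamma'\oplus\Gamma_0$. Let $D\subset F^\natural\cong\bT$ be the subtorus $\xi''=0$. Then $D\cong(\bC^*)^{2m}$. Since $\Gamma_0$ is the annihilator of $A$, the projection $\pi:D\to F$ makes $D$ a torsor over $A$ under a vector space of dimension $m$.

\begin{lemma}\label{extend}
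Near $D$ there is a submanifold $\cW_y\subset\cM$, smooth over the disc, with central fiber $D$. It contains the section $y$, and over $\tau\neq0$ it lies in $W\times T$. Moreover:
\begin{enumerate}
\item Its formal equations along $D$ are $a_\gamma=0$ for $\gamma\in\Gamma_0$.
\item For a small constant $c>0$, through each point of $D$ passes a section of $\cW_y$ over $|\tau|\le c(1+|p|)^{-2}$. The diameter of its image in $M_{Hod}$ tends to zero with $c$, uniformly in the point.
\end{enumerate}
\end{lemma}

\begin{proof}
Taylor's formula for $\la a_\gamma$ gives, up to an additive constant,
$$\log\chi^\gamma=Z_\gamma(b(\tau))/\la+\xi_\gamma(w,p)+O\big(|\tau|(1+|p|)^2\big)$$
in the region $|\tau|\le c(1+|p|)^{-2}$. In particular this region is covered by the tubes of Theorem \ref{local}. For $\gamma\in\Gamma_0$, evaluation along $y$ shows that the first term is holomorphic at $\tau=0$. Hence $v=\xi''+O(|\tau|(1+|p|)^2)$.

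The map $(w,p)\mapsto\xi$ is affine in $p$ with constant linear part. So its differential and the inverse differential are uniformly bounded. Take a box of fixed size in the variable $\xi$ about a point of $D$. In this box, over each sector, the equation $v=u(\chi)$ has a unique solution
$$\xi''=\phi(\tau,\xi')=O\big(|\tau|(1+|p|)^2\big),$$
by Cauchy's estimates and the contraction principle. The solutions agree on overlaps by Theorem \ref{local}(1). Being bounded, $\phi$ extends holomorphically to $\tau=0$. Its graphs define $\cW_y$. Fixing $\xi'$ gives (2). Part (1) holds because $u$ is flat.
\end{proof}

The curve $Y$ is not contained in the singular locus of $W$. So it lifts to a resolution $\tilde W\to W$ which is an isomorphism over the smooth locus. Around each puncture choose a small circle whose image avoids the singular locus. Along these circles, glue a neighborhood of the graph of the lift in $\tilde W\times T$ to neighborhoods of the sections in the $\cW_y$. The result is a complex manifold $\cW$ of dimension $2m+1$. It contains the compact curve $T$ and maps holomorphically to $\bar M\times T$.

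\subsection{Counting sections}
Let $H$ be an ample line bundle on $\bar M\times T$. Let $s$ be a section of $H^n$ which does not vanish identically on $W\times T$. Fix one puncture. Let $j$ be the order of $s|_{\cW_y}$ along $D$, and let $s_j$ be the restriction of $s/\tau^j$ to $D$. It is a nonzero holomorphic section of $\pi^*L^n$, where $L$ is the pullback of $H$ to $A$. Let $\nu$ be the multiplicity of $s$ along $T\subset\cW$. The constants below do not depend on $n$ or $s$.

\begin{lemma}\label{degree}
On each fiber of $\pi$, $s_j$ is a polynomial of degree at most $2j$.
\end{lemma}

\begin{proof}
The section $s$ is bounded on $\bar M\times T$. Along each disc of Lemma \ref{extend}(2), $H$ has a trivialization with uniformly bounded norm and inverse. The Schwarz lemma on these discs gives $|s_j|=O((1+|p|)^{2j})$.
\end{proof}

\begin{lemma}\label{ineq1}
There is a constant $C$ such that $j\le C(n+\nu)$.
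\end{lemma}

\begin{proof}
Let $\mathcal E$ be the conormal bundle of $T$ in $\cW$. The leading term of $s$ along $T$ is a nonzero section of $\mathrm{Sym}^\nu\mathcal E\otimes H^n$. It vanishes to order at least $j$ at the puncture. Embed $\mathcal E$ in a sum of copies of a line bundle $\mathcal L$. Then $j\le\nu\deg\mathcal L+n\deg H|_T$.
\end{proof}

\begin{lemma}\label{ineq2}
For every $\eta>0$ there is a constant $C_\eta$ such that $\nu\le C_\eta n+\eta j$.
\end{lemma}

\begin{proof}
The number $\nu$ is at most the multiplicity of $s_j$ at $o$. Give $L$ a metric with translation invariant curvature, and put $x=\re\xi'$. For a suitable $C$, the function $\psi=\log|s_j|+Cn|x|^2$ is plurisubharmonic on $D\cong(\bC^*)^{2m}$. Its supremum over a fiber of $x$ is convex in $x$. So $\Psi(R)=\sup_{|x|\le R}\psi$ is convex and increasing.

In the coordinates $\xi'$, a ball of some fixed radius $R_0\ge1$ about $o$ covers the compact torus $x=0$. Compare it with the ball of radius $R_1=3R_0$. The three circles theorem bounds the multiplicity by $\Psi(R_1)-\Psi(0)$.

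On each fiber of $\pi$, $x$ is a real affine isomorphism, with linear part independent of the fiber. By Lemma \ref{degree} and Bernstein's growth inequality for polynomials,
$$\Psi(R)-\Psi(R_1)\le CnR^2+2j\log(CR)\qquad\text{for }R>R_1.$$
Convexity now gives
$$\nu\le\Psi(R_1)-\Psi(0)\le\frac{R_1}{R-R_1}\big(CnR^2+2j\log(CR)\big).$$
Take $R$ large.
\end{proof}

\subsection{Proof of Theorem \ref{curve}}
Lemmas \ref{ineq1} and \ref{ineq2} give $j\le Cn$. Filter the restrictions of sections of $H^n$ to $W\times T$ by $j$. By Lemma \ref{degree}, the $j$-th graded piece has dimension at most $h^0(A,L^n)\binom{2j+m}{m}$. So the restrictions form a space of dimension
$$O\Big(\sum_{j\le Cn}n^m(1+j)^m\Big)=O(n^{2m+1}).$$
Therefore the Zariski closure of $W$ in $M_{DR}$ has dimension at most $2m$. Since $W$ is an irreducible closed analytic subset of dimension $2m$, it equals this closure.

It remains to describe $W$ algebraically. Take an algebraic local extension of $h$ at $y(0)$. Consider the formal arcs $y'\in M_{Hod}(\bC[[\tau]])$ satisfying
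$$y'(0)=y(0),\qquad\la(y')=\tau^\ell,\qquad h(y')\equiv h(y)\bmod\tau^{\ell+1},$$
$$(y')^*da_\gamma=0\quad\text{for all }\gamma\in\ker\big(H^1_{dR}(F)\to H^1_{dR}(A)\big).$$
By Lemma \ref{extend}(1), these are exactly the formal sections of $\cW_y$ through $o$. Hence $W$ is the Zariski closure in $M_{DR}$ of the points $\rho(y')$.

By Proposition \ref{formal}(3) and the last description of $A$ in \ref{arc}, all these conditions commute with $\sigma\in Gal(\bC/\bQ)$. Regularity at infinity is also preserved by $\sigma$. So the conjugate of $W$ is the Betti closure of $Y^\sigma$. This proves absoluteness. Taking $\sigma$ trivial on $\Qb$ shows that $W$ is defined over $\Qb$ in $M_{DR}$. \qed

\section{Proof of Theorem \ref{main}}

We find a curve in $Y$ with the same Betti closure. If $Y$ is a point there is nothing to prove. Otherwise its boundary is nonempty, because $M_B$ is affine. The boundary has pure codimension one. By hypothesis, its non-regular part has codimension at least two in $\bar Y$.

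\subsection{Choice of a curve}
Choose a general $\Qb$-point of a boundary divisor in the normalization of $\bar Y$. Take algebraic local coordinates there, the first of which defines the divisor. Extract a suitable root of the first coordinate, and write the coordinates as $(\tau^q,\zeta)$. Then for some $\ell$ the map
$$y(\tau,\zeta)=\tau^\ell\,\nabla(\tau^q,\zeta)$$
is holomorphic into $M_{Hod}$, with $y(0,0)$ in a regular fiber $F$. Indeed, this holds at the generic point of the divisor by the valuative criterion, hence on an open subset.

The series $a_\gamma(y(\tau,\zeta))$ and the constant $1$ span a finite-dimensional subspace of $\tau^{-\ell}\bC[[\tau,\zeta]]$. For large $N$, the substitution $\zeta_i=\tau^{qN^i}$ is injective on it: take a basis with distinct lexicographically least monomials. Injectivity persists for every branch with sufficiently high contact with this one.

Cut the normalization of $\bar Y$ by general hypersurfaces over $\Qb$ of large degree containing the corresponding jet. We obtain an irreducible curve $Y_1\subset Y$ which has such a branch, and whose closure avoids the non-regular part of the boundary. Let $W_1$ be its Betti closure. Theorem \ref{curve} applies to $Y_1$.

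\subsection{Conclusion}
Let $\Gamma_0$ be the lattice attached to the chosen branch, with the normalization of \ref{arc}. By injectivity, $a_\gamma(y(\tau,\zeta))=0$ identically for $\gamma\in\Gamma_0$. By Theorem \ref{local}(2), every arc $\zeta=c\tau$ is mapped into $W_1$. Hence the ideal of $W_1$ vanishes on an open subset of $Y$, and so on all of $Y$. Thus $W=W_1$.

This proves (1) and (3), and shows that $W$ is absolute. The conjugate $W^\sigma$ is the Betti closure of $Y_1^\sigma$, and it contains $Y^\sigma$. So it is the Betti closure of $Y^\sigma$, which proves (2). \qed

\end{document}
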